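# Kropholler's conjecture and the Stallings–Swan theorem for families

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Kropholler's 1988 conjecture, a relative form of Stallings' theorem on ends, for all groups. We also prove that a group of Bredon cohomological dimension one with respect to an arbitrary family of subgroups has geometric dimension one with respect to that family. Both results follow from one theorem: if a group acts on a CAT(0) cube complex and every hyperplane stabiliser has bounded orbits, then it acts on a tree with exactly the same bounded subgroups. No finiteness condition is imposed on the group, the stabilisers or the complex.

## 1. Introduction

Actions on trees are simplicial and without inversions.

### 1.1 Kropholler's conjecture

Let $H\le G$. A subset of $G$ is *$H$-finite* if it lies in finitely many cosets $Hg$. A set $A\subseteq G$ is *$H$-almost invariant* if $A\triangle Ag$ is $H$-finite for every $g\in G$. It is *proper* if neither $A$ nor $G\setminus A$ is $H$-finite.

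Stallings' theorem says that a finitely generated group with a proper $\{1\}$-almost invariant set splits over a finite subgroup. In 1988 Kropholler conjectured that a finitely generated group with a proper $H$-almost invariant set $A=AH$ splits over a subgroup commensurable with a subgroup of $H$. The equivalent form with $A=HAH$ is the Kropholler–Roller conjecture. Dunwoody [D5, Conjecture 2.1] states a version for arbitrary groups.

One or other form was known in the following cases (see [Pe]):

* for Poincaré duality groups, by Kropholler and Roller;
* for $H$ virtually polycyclic, or finitely generated and commensurated, by Dunwoody and Roller [DR];
* for quasiconvex subgroups of hyperbolic groups, by Sageev [Sa2];
* under an $\ell^2$-Betti number inequality, by Kar and Niblo [KN];
* under a cubical cocompactness hypothesis, by Hagen and Touikan [HT];
* for $H$ commensurated or of finite splitting height, by Petrosyan [Pe].

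Dunwoody proposed a general proof [D4] based on his theory of structure trees for networks [D3], and later a second proof. Both have gaps, as he explains in [D5].

**Theorem A.** *Let $G$ be any group, let $H\le G$, and suppose that $G$ has a proper $H$-almost invariant subset $A=AH$. Then $G$ acts on a tree with no global fixed vertex, so that $H$ is a vertex stabiliser and every edge stabiliser has a finite-index subgroup conjugate into $H$.*

*If $G$ is generated by $H$ and a finite set, then $G$ splits nontrivially, as an amalgam or an HNN extension, over a subgroup commensurable with a subgroup of $H$.*

### 1.2 Dimension one for families

A *family* $\mathcal F$ is a nonempty set of subgroups of $G$ closed under conjugation and passage to subgroups. Write $\operatorname{cd}_{\mathcal F}G$ for the Bredon cohomological dimension and $\operatorname{gd}_{\mathcal F}G$ for the least dimension of a classifying space $E_{\mathcal F}G$.

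It is conjectured that $\operatorname{cd}_{\mathcal F}G=1$ if and only if $\operatorname{gd}_{\mathcal F}G=1$ [GMP, Conjecture 1.7]. The principal known cases are:

* the trivial family (Stallings [St], Swan [Sw]);
* the family of finite subgroups (Dunwoody [D1]);
* the virtually cyclic subgroups of a countable group (Degrijse [De]);
* families not containing all finite subgroups (Grant, Meir and Patchkoria [GMP]).

**Theorem B.** *For every group $G$ and every family $\mathcal F$, we have $\operatorname{cd}_{\mathcal F}G\le1$ if and only if some $G$-tree is a model for $E_{\mathcal F}G$. In particular, $\operatorname{cd}_{\mathcal F}G=1$ if and only if $\operatorname{gd}_{\mathcal F}G=1$.*

### 1.3 The main theorem

Let $W$ be a $G$-set, and let $o\subseteq W$ be such that $go\triangle o$ is finite for all $g\in G$. Then $G$ acts isometrically on the *almost equality class*
$$Q=\{x\subseteq W: x\triangle o\text{ is finite}\},\qquad d(x,y)=|x\triangle y|.$$
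Call a subgroup *elliptic* if it fixes a point of $Q$.

**Theorem C.** *Suppose that $G_w$ is elliptic for every $w\in W$. Then there is a $G$-tree $T$ such that*

1. *a subgroup of $G$ fixes a vertex of $T$ if and only if it is elliptic;*
2. *every edge stabiliser of $T$ has a finite orbit in $W$.*

When all $G_w$ are finite, this follows from the Almost Stability Theorem of Dicks and Dunwoody [DD, III.8.5], which in that case also gives $VT=Q$. Roller [Ro] asked for a version of that theorem with arbitrary stabilisers.

Taking $W$ to be the set of half-spaces of a cube complex, and using Lemma 2.1 below, gives the following.

**Corollary D.** *Let $G$ act on a CAT(0) cube complex so that every hyperplane stabiliser has bounded orbits in the combinatorial metric. Then $G$ acts on a tree in which the subgroups fixing a vertex are exactly those with bounded orbits in the complex. Each edge stabiliser virtually stabilises a hyperplane.*

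### 1.4 Method and quoted results

The hypothesis of Theorem C gives each coordinate $w$ a centre $z(w)\in Q$. We assign to each edge of the cube $Q$ a *rank*, its distance from the centre of its own coordinate. Consider a subset of $Q$ that depends on finitely many coordinates. Its coboundary is usually infinite, but it has only finitely many edges of least rank. We use their number as a capacity. Essential sets of optimal rank and capacity cross only finitely many of their translates, and at that point the classical theory of structure trees applies.

Apart from elementary facts on trees and Hilbert space, we use three known results.

**(I) Dual graphs** [Sa1, Ni]. Suppose a set $V$ carries a collection of partitions into two nonempty sides, and any two points are separated by only finitely many of them. Consider the choices of one side of each partition such that any two chosen sides meet, and such that all but finitely many chosen sides contain a given point. Join two such choices if they differ on exactly one partition. The resulting graph is connected.

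**(II) Structure trees** [DD, II.2.20]; see also [D2] and [D3, §3]. Let $L$ act on a connected graph $\Gamma$, not necessarily locally finite, and let $k\ge1$. There are an $L$-tree $T$ and an $L$-map $\nu:V\Gamma\to VT$ such that:

* every edge stabiliser of $T$ has a finite orbit on the edges of $\Gamma$;
* every subset of $V\Gamma$ with at most $k$ coboundary edges equals $\nu^{-1}(Y)$ for some $Y\subseteq VT$ with finite coboundary.

Indeed, the cited theorem gives an invariant nested family of tight cuts, each with at most $k$ coboundary edges, whose Boolean combinations include all such subsets. Each edge of $\Gamma$ lies in the coboundary of only finitely many of these cuts. Take $T$ to be the barycentric subdivision of their dual tree.

**(III)** [GMP, Theorem 1.6]. A finite group has Bredon cohomological dimension at least $2$ with respect to any family of proper subgroups. This is used only for Theorem B.

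## 2. Rank and capacity

In Sections 2–6 we assume the hypothesis of Theorem C. Choosing fixed points for the stabilisers of orbit representatives gives a $G$-equivariant map
$$z:W\to Q.$$

**Lemma 2.1.** *A subgroup with a bounded orbit in $Q$ is elliptic. So is a subgroup with a finite orbit in $W$.*

*Proof.* The first statement is standard. The subgroup fixes the circumcentre $f$ of its orbit in the affine Hilbert space $1_o+\ell^2(W)$, so it fixes $\{w:f(w)>1/2\}\in Q$. For the second statement, apply $z$ to the finite orbit. ∎

Make $Q$ a connected graph by joining $x$ to $x\triangle\{w\}$ by an edge with *label* $w$. Each edge is uniquely of the form
$$e(w,F)=\{\,z(w)\triangle F,\ z(w)\triangle F\triangle\{w\}\,\},\qquad F\subseteq W\setminus\{w\}\text{ finite}.$$
Its *rank* is $|F|$. The action of $G$ preserves rank.

For $B\subseteq Q$, write $B^c=Q\setminus B$. We say that $B$ *separates* two points if it contains exactly one of them. Let $\delta B$ be the set of edges whose endpoints it separates, and let $\operatorname{supp}B$ be the set of labels of those edges. Two points that agree on $\operatorname{supp}B$ are joined by a path avoiding $\delta B$. So membership of $x$ in $B$ depends only on $x\cap\operatorname{supp}B$.

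Call $B$ a *cylinder* if its support is finite, and *nonconstant* if $B\neq\emptyset,Q$. A nonconstant cylinder has nonempty support. Hence:

> **(2.1)** A subgroup with a finite orbit on the nonconstant cylinders has a finite orbit in $W$, and so is elliptic.

For $r\ge0$, let $\mathcal B_r$ be the Boolean algebra of cylinders $B$ such that $\delta B$ has no edge of rank less than $r$. For $B\in\mathcal B_r$ put
$$\delta_rB=\{e\in\delta B:\operatorname{rank}e=r\},\qquad c_r(B)=|\delta_rB|.$$
Thus $c_r(B)=0$ if and only if $B\in\mathcal B_{r+1}$.

Let $\Sigma=\operatorname{supp}B$. If $e(w,F)\in\delta_rB$, then $w\in\Sigma$ and $e(w,F\cap\Sigma)\in\delta B$. The latter edge has rank at least $r$, so $F\subseteq\Sigma$. Therefore
$$c_r(B)\le|\operatorname{supp}B|^{\,r+1}.\tag{2.2}$$

## 3. Tame cylinders

Infinitely many translates of a cylinder may separate the same two points. In this section we decompose every cylinder into pieces for which this does not happen.

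Let $B$ be a cylinder with support $\Sigma$. Regard its indicator as a function $f:2^\Sigma\to\mathbb Z/2$. A *face* of $2^\Sigma$ is a set
$$C(a,U)=\{y\subseteq\Sigma: y\setminus U=a\setminus U\},\qquad a,U\subseteq\Sigma.$$
It is *proper* if $U\ne\Sigma$. It is *closed* if $z(w)\cap\Sigma\in C(a,U)$ for every $w\in U$.

Call $B$ *tame* if it is nonconstant and $f$ is constant on every proper closed face. Tameness is preserved by $G$ and by complementation.

**Lemma 3.1.** *Every $B\in\mathcal B_r$ is a Boolean combination of finitely many tame cylinders $B_i\in\mathcal B_r$ with $\operatorname{supp}B_i\subseteq\operatorname{supp}B$ and $\delta_rB_i\subseteq\delta_rB$.*

*Proof.* Use induction first on $|\Sigma|$, and then on the number of closed faces on which $f$ is nonconstant. If $B$ is constant or tame there is nothing to prove. Otherwise $f$ is nonconstant on a proper closed face $C=C(a,U)$. Define
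$$\pi(x)=(x\cap U)\cup(a\setminus U)\in C,\qquad B'=\{x\in Q:f(\pi x)=1\},\qquad B''=B\triangle B'.$$
Then $\operatorname{supp}B'\subseteq U$. Since $C$ is closed, for $w\in U$ and finite $F\subseteq W$ we have
$$\pi\bigl(z(w)\triangle F\bigr)=\bigl(z(w)\triangle(F\cap U)\bigr)\cap\Sigma .$$
So for $w\in U$,
$$e(w,F)\in\delta B'\iff e(w,F\cap U)\in\delta B.$$
It follows that $B'\in\mathcal B_r$ and $\delta_rB'\subseteq\delta_rB$. As $\delta B''=\delta B\triangle\delta B'$, we also have $B''\in\mathcal B_r$, $\delta_rB''\subseteq\delta_rB$ and $\operatorname{supp}B''\subseteq\Sigma$.

The induction hypothesis applies to $B'$, which has smaller support. It remains to see that it applies to $B''$, whose indicator on $2^\Sigma$ is $f+f\pi$.

This function vanishes on $C$. Let $C'=C(a',U')$ be a closed face on which $f$ is constant. If $U\cap U'=\emptyset$, then $\pi$ is constant on $C'$. If instead $w\in U\cap U'$, then $z(w)\cap\Sigma\in C\cap C'$, so the two faces meet and $\pi(C')\subseteq C'$. In both cases $f+f\pi$ is constant on $C'$. So $B''$ either has smaller support than $B$, or has the same support and is nonconstant on fewer closed faces. ∎

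**Lemma 3.2.** *Given $x,y\in Q$ and $k\ge1$, only finitely many tame cylinders with support of size at most $k$ separate $x$ and $y$.*

*Proof.* Define finite subsets of $W$ by
$$P_0=x\triangle y,\qquad P_{i+1}=P_i\cup\bigcup_{w\in P_i}\bigl(z(w)\triangle x\bigr).$$
Let $B$ be such a cylinder, with support $\Sigma$. For some $i\le k$ we have $\Sigma\cap P_i=\Sigma\cap P_{i+1}$. Call this set $U$.

For $w\in U$ we have $(z(w)\triangle x)\cap\Sigma\subseteq U$, so the face $C(x\cap\Sigma,U)$ is closed. It contains $x\cap\Sigma$ and $y\cap\Sigma$, so $f$ is nonconstant on it. Tameness gives $U=\Sigma$, and hence $\Sigma\subseteq P_k$. Only finitely many cylinders have support in $P_k$. ∎

## 4. A well-ordered system of cuts

Set $(r_0,\kappa_0)=(0,1)$ and
$$(r_{n+1},\kappa_{n+1})=\begin{cases}(r_n,\ \kappa_n-1)&\text{if }\kappa_n>1,\\ (r_n+1,\ 3^{(n+1)(r_n+2)})&\text{if }\kappa_n=1.\end{cases}$$
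Then $\kappa_n\geq 1$ and $r_n\to\infty$. Put
$$\mathcal C_n=\{B\in\mathcal B_{r_n}:\ |\operatorname{supp}B|\le3^n,\ c_{r_n}(B)\le\kappa_n\}.$$

From now on, a *cut* is a tame cylinder that belongs to some $\mathcal C_n$. Its *depth* is the largest such $n$. This exists because the coboundary is nonempty and $r_n\to\infty$. The half-spaces $\{x:w\in x\}$ and their complements are cuts, since they are tame and lie in $\mathcal C_0$.

**Lemma 4.1.**

(a) *Any two points of $Q$ are separated by only finitely many cuts.*

(b) *If $D\in\mathcal B_{r_n}$, $|\operatorname{supp}D|\le3^{n+1}$ and $c_{r_n}(D)<\kappa_n$, then $D$ is a Boolean combination of cuts of depth greater than $n$.*

*Proof.* (a) Join the two points by a path whose edges have rank at most $R$. No member of $\mathcal C_n$ with $r_n>R$ separates them. Apply Lemma 3.2 for the finitely many remaining $n$.

(b) We have $D\in\mathcal C_{n+1}$. This is immediate if $\kappa_n>1$. If $\kappa_n=1$, then $D\in\mathcal B_{r_n+1}$ and (2.2) applies. By Lemma 3.1, $D$ is a Boolean combination of tame members of $\mathcal C_{n+1}$. ∎

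Partition the cuts into classes of the form $\{gB,\,gB^c:g\in G\}$. Well-order these classes as $(\mathcal W_\alpha)_{\alpha<\theta}$ so that depth is nondecreasing in $\alpha$. A member of $\mathcal W_\alpha$ has *type* $\alpha$.

Let $L\le G$. Call $D\subseteq Q$ *$L$-small* if $D\cap Lx$ is bounded for every $x\in Q$. Call $D$ *$L$-essential* if neither $D$ nor $D^c$ is $L$-small. The $L$-small sets form an $L$-invariant ideal, so the sets that are not $L$-essential form a Boolean algebra. If $K\le L$, every $K$-essential set is $L$-essential.

Define the *level* $\lambda(L)\le\theta$ to be the least ordinal $\alpha$ such that no cut of type $\ge\alpha$ is $L$-essential. Then $K\le L$ implies $\lambda(K)\le\lambda(L)$.

**Lemma 4.2.** *Let $B$ be a cut, $L\le G$ and $x\in Q$.*

(a) *If $B\cap Lx$ is bounded, then $B$ is $L$-small. In particular, an $L$-essential cut separates two points of every $L$-orbit.*

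(b) *If $L$ is not elliptic and $B$ is $L$-small, then $x$ lies in only finitely many $L$-translates of $B$.*

*Proof.* (a) Fix $y\in Q$ and consider $g\in L$ with $gy\in B$. If $gx\in B$, then $gy$ is within $d(x,y)$ of the bounded set $B\cap Lx$. Otherwise $g^{-1}B$ is one of the finitely many cuts separating $x$ and $y$. Such elements $g$ lie in finitely many cosets $G_Bg_i$. Each set $G_Bg_iy$ is bounded, since the stabiliser $G_B$ is elliptic by (2.1).

(b) The sets $gB\cap Lx$, for $g\in L$, all have the same finite diameter. Choose $y\in Lx$ with $d(x,y)$ larger than this diameter. Every translate containing $x$ then separates $x$ from $y$, and Lemma 4.1(a) applies. ∎

**Lemma 4.3.** *If $\lambda(L)=0$, then $L$ is the union of a chain $K_1\le K_2\le\cdots$ of elliptic subgroups such that every elliptic subgroup of $L$ lies in some $K_n$.*

*Proof.* We may assume that $L$ is not elliptic, so $Q$ is not $L$-small. For each $w\in W$, exactly one of the two half-spaces with label $w$ is $L$-small. Call it $B_w$, and put $S(x)=\{w:x\in B_w\}$. The map $S$ is $L$-equivariant, and $S(x)\triangle S(y)=x\triangle y$. By Lemma 4.2(b), $S(x)$ meets each $L$-orbit in $W$ in a finite set.

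Fix $p\in Q$. If $S(p)$ were finite, then $y=p\triangle S(p)$ would be the unique point with $S(y)=\emptyset$, and $L$ would fix it. So $S(p)$ meets an infinite sequence of distinct $L$-orbits $O_1,O_2,\dots$.

Let $K_n$ be the subgroup of $L$ preserving $S(p)\cap O_i$ for all $i\ge n$. It is elliptic by Lemma 2.1. For $g\in L$, the set $gS(p)=S(gp)$ differs from $S(p)$ by a finite set, so $g\in K_n$ for large $n$. A subgroup of $L$ fixing a point $y$ preserves $S(y)$, which agrees with $S(p)$ on all but finitely many $O_i$. So it lies in some $K_n$. ∎

## 5. The splitting step

**Proposition 5.1.** *Let $\alpha<\theta$ and $L\le G$, with $\lambda(L)\le\alpha+1$. Let $\mathcal E$ be the set of $L$-essential cuts of type $\alpha$. There is an $L$-tree $T$ such that:*

(a) *every edge stabiliser has a finite orbit in $W$;*

(b) *$\lambda(L_t)\le\alpha$ for every vertex $t$;*

(c) *if $K\le L$, $x\in Q$, and no member of $\mathcal E$ separates two points of $Kx$, then $K$ fixes a vertex. In particular, every elliptic subgroup of $L$ fixes a vertex.*

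*Proof.* If $\mathcal E=\emptyset$, take a single vertex. So assume $\mathcal E\ne\emptyset$. In Steps 1–3, "small" and "essential" refer to $L$. The set $\mathcal E$ is invariant under $L$ and under complementation.

Let $n$ be the depth of the cuts of type $\alpha$. Write $r=r_n$, $\kappa=\kappa_n$ and $c=c_r$. For $D\in\mathcal B_r$, let $N(D)\subseteq Q$ be the finite set of endpoints of edges in $\delta_rD$.

**Step 1: minimality.** A cut of depth greater than $n$ has type greater than $\alpha$, so it is not essential. Lemma 4.1(b) therefore gives:

> **(5.1)** If $D\in\mathcal B_r$ is essential and $|\operatorname{supp}D|\le3^{n+1}$, then $c(D)\ge\kappa$.

In particular, $c(B)=\kappa\ge1$ for every $B\in\mathcal E$.

**Step 2: corners.** The following claim plays the role of Kropholler's corner lemma (see [Pe, §4]).

*Claim. Let $B\in\mathcal E$ and $D\in\mathcal B_r$, with $|\operatorname{supp}D|\le2\cdot3^n$. Suppose that $N(D)\cap B=\emptyset$ and that $B\setminus D$ is not small. Then $N(B)\cap D=\emptyset$, and $B\cap D$ is a small member of $\mathcal B_{r+1}$.*

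An edge of rank $r$ with an endpoint in $B$ is not in $\delta D$. So its endpoints are both in $D$ or both outside $D$. This gives a disjoint union
$$\delta_rB=\delta_r(B\cap D)\ \sqcup\ \delta_r(B\setminus D),$$
where the edges of the first part lie in $D$ and those of the second lie outside $D$.

Both $B\cap D$ and $B\setminus D$ have support of size at most $3^{n+1}$. Their complements contain $B^c$, so are not small. Hence $B\setminus D$ is essential, and (5.1) gives $c(B\setminus D)\ge\kappa=c(B)$. Thus $\delta_r(B\cap D)=\emptyset$. This shows that $N(B)\cap D=\emptyset$ and $B\cap D\in\mathcal B_{r+1}$. By (5.1) again, $B\cap D$ is not essential, so it is small. The claim is proved.

**Step 3: finitely many crossings.** Put
$$V=\bigcup_{B\in\mathcal E}N(B),$$
a nonempty $L$-invariant subset of $Q$.

Suppose that $D\in\mathcal B_{r+1}$ is small and $|\operatorname{supp}D|\le2\cdot3^n$. Then $N(D)=\emptyset$, and $B\setminus D$ is not small for any $B\in\mathcal E$. The claim applies to every $B\in\mathcal E$ and gives $D\cap V=\emptyset$.

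Now let $B,B'\in\mathcal E$, and suppose that $B$ separates no two points of $N(B')$. After complementing $B$ if necessary, $N(B')\cap B=\emptyset$. After complementing $B'$ if necessary, $B\setminus B'$ is not small. By the claim, $B\cap B'$ is a small member of $\mathcal B_{r+1}$. Its support has size at most $2\cdot3^n$, so it misses $V$ by the previous paragraph. We have shown:

> **(5.2)** If $B,B'\in\mathcal E$ and $B$ separates no two points of $N(B')$, then one of $B\cap B'$, $B\cap B'^c$, $B^c\cap B'$, $B^c\cap B'^c$ is disjoint from $V$.

Let $m$ be the number of cuts that separate two points of $N(B')$. It is finite by Lemma 4.1(a). It is the same for all $B'\in\mathcal W_\alpha$, by $G$-invariance.

**Step 4: the tree.** We pass to a dual graph with finite hyperplanes and apply structure trees, as in the proof of [Pe, Lemma 4.1].

Each $B\in\mathcal E$ separates two points of $N(B)$, so it partitions $V$ into two nonempty sides. By Lemma 4.1(a), each such partition comes from only finitely many cuts, and these partitions satisfy the hypothesis of (I).

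An *orientation* is a subset $\sigma\subseteq\mathcal E$ containing exactly one member of each pair $\{B,B^c\}$. It is *consistent* if $B\cap B'\cap V\ne\emptyset$ for all $B,B'\in\sigma$. The *distance* between two orientations is the number of pairs on which they differ. Each $x\in Q$ gives an orientation
$$\sigma_x=\{B\in\mathcal E:x\in B\},$$
which is consistent if $x\in V$. Any two $\sigma_x$ are at finite distance.

Let $\Gamma$ be the graph whose vertices are the consistent orientations at finite distance from the $\sigma_x$. Two vertices are adjacent if they differ exactly on the cuts inducing one partition of $V$. This is the graph in (I), so it is a connected $L$-graph.

For $B'\in\mathcal E$ let $\widehat{B'}=\{\sigma\in V\Gamma:B'\in\sigma\}$, and consider an edge in the coboundary of $\widehat{B'}$. Its two ends make the same choice from each pair $\{B,B^c\}$ that induces a different partition from $B'$. The chosen set meets both $B'\cap V$ and $B'^c\cap V$. By (5.2), this determines the choice unless $B$ separates two points of $N(B')$. Hence $\widehat{B'}$ has at most $2^m$ coboundary edges.

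Apply (II) with $k=2^m$ to obtain an $L$-tree $T$ and a map $\nu:V\Gamma\to VT$.

*Proof of (a).* An edge stabiliser of $T$ has a finite orbit on the edges of $\Gamma$. Each edge of $\Gamma$ determines a finite nonempty subset of $\mathcal E$, so the stabiliser has a finite orbit on $\mathcal E$. Now apply (2.1).

*Proof of (b).* Cuts of type $\ge\alpha$ outside $\mathcal E$ are not $L$-essential, so they are not $L_t$-essential. Let $B\in\mathcal E$, and write $\widehat B=\nu^{-1}(Y)$, where $Y\subseteq VT$ has finite coboundary. After complementing, assume $t\notin Y$. Fix $v\in V$ and put $u=\nu(\sigma_v)$.

If $g\in L_t$ and $gv\in B$, then $gu\in Y$. So $g$ carries an edge of the segment $[t,u]$ to a coboundary edge $e$ of $Y$. Such elements $g$ lie in finitely many cosets $L_eg_i$, and each $L_e$ is elliptic by (a). Thus $B\cap L_tv$ is bounded. By Lemma 4.2(a), $B$ is $L_t$-small.

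*Proof of (c).* The hypothesis says that $K$ fixes $\sigma_x$. We claim that an orientation $\tau$ at finite distance $j$ from the set $V\Gamma$ has at most $2^j$ nearest vertices.

This is clear for $j=0$. If $j>0$, then $\tau$ contains $B,B'$ with $B\cap B'\cap V=\emptyset$. Every vertex omits $B$ or $B'$. So each nearest vertex is at distance $j-1$ from one of the two orientations obtained from $\tau$ by reversing $B$ or $B'$, and it is a nearest vertex to that orientation. The claim follows by induction.

The vertices nearest to $\sigma_x$ therefore form a finite nonempty $K$-invariant set. So $K$ has a finite orbit in $T$, and fixes a vertex. ∎

**Remark 5.2.** This already suffices for Kropholler's conjecture in its original form. Suppose that $G$ is finitely generated and not elliptic. By Lemma 4.1(a), applied to the generators, the cuts separating points of $Go$ have finitely many types. By Lemmas 4.2(a) and 4.3, $\lambda(G)$ is then a successor $\alpha+1$. By (b), the tree of Proposition 5.1 has no global fixed vertex. The next section removes finite generation and obtains the exact class of elliptic subgroups.

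## 6. Proof of Theorem C

Let $L\le G$. We use the following terms.

* An $L$-tree is *admissible* if its edge stabilisers are elliptic and every elliptic subgroup of $L$ fixes a vertex. The trees of Proposition 5.1 are admissible.
* An $L$-tree is *exact* if the subgroups of $L$ fixing a vertex are precisely the elliptic ones.
* The subgroup $L$ is *good* if it has an exact tree.
* For $K\le L$, an $L$-tree *extends* a $K$-tree $S$ if it contains $S$ as a $K$-subtree and $L_s\le K$ for every vertex $s$ of $S$. This relation is transitive.

**Lemma 6.1.** *If $L$ has an admissible tree $T$ with good vertex stabilisers, then $L$ is good. Moreover, an exact $L$-tree can be chosen to extend a given exact tree for one vertex stabiliser.*

*Proof.* This is the usual blow-up. For each vertex $t$ in a set of orbit representatives, choose an exact $L_t$-tree $S_t$, and replace the orbit $Lt$ by $L\times_{L_t}S_t$. Each vertex of $T$ has now been replaced by a tree.

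For each end of each edge $e$ of $T$, the elliptic group $L_e$ fixes a vertex of the tree placed at that end. Attach $e$ there, making the choices equivariantly. The result is an $L$-tree. Its vertex stabilisers are conjugates of those of the trees $S_t$, so they are elliptic. An elliptic subgroup fixes a vertex of $T$, and hence a vertex of the tree replacing it. The new tree extends each $S_t$. ∎

We prove that every $L\le G$ is good, by transfinite induction on $\lambda=\lambda(L)$.

**The case $\lambda=0$.** Take $K_n$ as in Lemma 4.3. The graph with vertex set $\bigsqcup_nL/K_n$ and edges joining $gK_n$ to $gK_{n+1}$ is an exact $L$-tree.

**The case $\lambda=\alpha+1$.** Apply Proposition 5.1, the induction hypothesis and Lemma 6.1.

**The case of a limit ordinal $\lambda$.** Fix $p\in Q$. For $\alpha\le\lambda$, let $\mathcal A_\alpha$ be the $L$-invariant set of $L$-essential cuts of type $\ge\alpha$. Put
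$$K_\alpha=\{g\in L:\text{no member of }\mathcal A_\alpha\text{ separates }p\text{ and }gp\}.$$
This is the stabiliser in $L$ of $\{B\in\mathcal A_\alpha:p\in B\}$. The subgroups $K_\alpha$ increase with $\alpha$, and $K_\lambda=L$. They have three further properties.

*(i) For $\alpha<\lambda$, we have $\lambda(K_\alpha)\le\alpha$, so every subgroup of $K_\alpha$ is good.*

A $K_\alpha$-essential cut is $L$-essential, and it separates two points of $K_\alpha p$ by Lemma 4.2(a). So its type is less than $\alpha$.

*(ii) If $\gamma\le\lambda$ is a limit ordinal, then every element of $K_\gamma$, and every elliptic subgroup of $K_\gamma$, lies in some $K_\alpha$ with $\alpha<\gamma$.*

For elements this follows from Lemma 4.1(a). Suppose $J\le K_\gamma$ fixes $x\in Q$. Choose $\alpha<\gamma$ so that no cut with type in $[\alpha,\gamma)$ separates $p$ and $x$. For $g\in J$, no such cut separates $gp$ and $x$ either, so none separates $p$ and $gp$. Hence $J\le K_\alpha$.

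*(iii) For $\alpha<\lambda$, the group $K=K_\alpha$ is a vertex stabiliser in an admissible tree for $M=K_{\alpha+1}$.*

If $K$ is elliptic, take the star with leaves $M/K$ and centre fixed by $M$.

Suppose $K$ is not elliptic. By (i), Proposition 5.1 applies to $M$ and $\alpha$. The $M$-essential cuts of type $\alpha$ belong to $\mathcal A_\alpha$, so by part (c) the group $K$ fixes a vertex $t$ of the resulting tree. We show that $M_t=K$.

Let $B$ be an $L$-essential cut of type $\alpha$. By part (b), after complementing we may assume that $B$ is $M_t$-small. The group $M_t\ge K$ is not elliptic. So by Lemma 4.2(b) the set
$$\{gB:g\in M_t,\ p\in gB\}$$
is finite. It is $K$-invariant, because $K\le M_t$ and no member of $\mathcal A_\alpha$ separates two points of $Kp$. Since $K$ is not elliptic, (2.1) forces this set to be empty. Thus $B\cap M_tp=\emptyset$.

So no $L$-essential cut of type $\alpha$ separates two points of $M_tp$. As $M_t\le K_{\alpha+1}$, it follows that $M_t\le K_\alpha$. This proves (iii).

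We now construct exact $K_\alpha$-trees $T_\alpha$ for $\alpha\le\lambda$, each extending all its predecessors. The tree $T_0$ exists by (i). Given $T_\alpha$, properties (i) and (iii) and Lemma 6.1 give $T_{\alpha+1}$.

At a limit $\gamma$, put $T_\gamma=\bigcup_{\alpha<\gamma}T_\alpha$. By (ii), this is a $K_\gamma$-tree in which every elliptic subgroup of $K_\gamma$ fixes a vertex. The stabiliser of a vertex of $T_\alpha$ does not grow at later stages, so it remains elliptic. Hence $T_\gamma$ is exact and extends its predecessors.

The tree $T_\lambda$ shows that $L$ is good. This completes the induction.

In particular, $G$ has an exact tree $T$. Choose a $G$-map $\phi:VT\to Q$, and collapse every edge whose endpoints have the same image. The map $\phi$ descends to the vertices of the new tree, so that tree is still exact. The stabiliser of a surviving edge with endpoints $u,u'$ preserves the finite nonempty set $\phi(u)\triangle\phi(u')\subseteq W$. This proves Theorem C. ∎

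## 7. Proof of Theorem A

Put $Y=A^{-1}$. Then $HY=Y$, and for each $g\in G$ the set $gY\triangle Y$ lies in finitely many left cosets of $H$. Neither $Y$ nor its complement lies in finitely many left cosets. In particular, $G/H$ is infinite. Define
$$W=\{(v,Z):v\in G/H,\ Z\subseteq v\},\qquad o=\{(v,Y\cap v):v\in G/H\},$$
with $G$ acting by left translation.

We have $go=\{(v,gY\cap v):v\in G/H\}$. So $go\triangle o$ is finite, and $H$ fixes $o$. The stabiliser of $(gH,Z)$ lies in $gHg^{-1}$, which fixes $go$. Thus Theorem C applies.

The group $G$ is not elliptic. Indeed, suppose it fixes $x\in Q$. For all but finitely many $v$, the set $x$ contains exactly one pair with first entry $v$, namely $(v,Y\cap v)$. By transitivity on the infinite set $G/H$, it contains exactly one pair $(v,Z_v)$ for every $v$. The set $\bigcup_vZ_v$ is invariant under left translation, so it is $\emptyset$ or $G$. But it agrees with $Y$ outside finitely many cosets, a contradiction.

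Theorem C now gives a $G$-tree with no global fixed vertex, in which $H$ fixes a vertex $t$. Every edge stabiliser has a finite-index subgroup fixing an element of $W$, and that subgroup is conjugate into $H$. Adjoin a leaf $gH$ at $gt$ for each coset $gH$. This makes $H$ a vertex stabiliser and proves the first assertion.

Now suppose $G=\langle H,S\rangle$ with $S$ finite. If every element of $G$ fixed a vertex, then $G$ would be the increasing union of the vertex stabilisers along a ray starting at $t$ [DD, I.4.12]. One of these stabilisers would contain $H\cup S$, which is impossible. So some element translates along an axis.

Collapse all edges outside the orbit of one edge of this axis. The resulting tree has one orbit of edges, and the element still acts on it by a nontrivial translation. So $G$ splits nontrivially over an edge stabiliser. After conjugation, that stabiliser is commensurable with a subgroup of $H$. ∎

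## 8. Proof of Theorem B

A Bredon module is a contravariant functor from the category of orbits $G/K$, $K\in\mathcal F$, to abelian groups. A $G$-set $X$ gives the module
$$\underline{\mathbb Z}[X]:G/K\mapsto\mathbb Z[X^K].$$
The free modules are those of this form with all stabilisers of $X$ in $\mathcal F$. By definition, $\operatorname{cd}_{\mathcal F}G$ is the projective dimension of the constant module $\underline{\mathbb Z}$.

A tree that is a model for $E_{\mathcal F}G$ gives a free resolution of length at most one. Conversely, suppose that $\operatorname{cd}_{\mathcal F}G\le1$.

Let $X=\bigsqcup_{K\in\mathcal F}G/K$. The kernel of the surjection $\underline{\mathbb Z}[X]\to\underline{\mathbb Z}$ is projective, so it is a summand of a free module $\underline{\mathbb Z}[E]$. Evaluate at $G/1$, and let $I$ be the kernel of the augmentation $\mathbb ZX\to\mathbb Z$. We obtain $\mathbb ZG$-maps
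$$i:I\to\mathbb ZE,\qquad s:\mathbb ZE\to I,\qquad si=\mathrm{id}_I.$$

Let $W$ be the set of pairs $(e,\varphi)$, where $e\in E$ and $\varphi:X\to\mathbb Z$ satisfies
$$\varphi(u)-\varphi(v)=\text{the coefficient of }e\text{ in }i(u-v)\qquad\text{for all }u,v\in X.$$
For each $e$, such a function exists and is unique up to adding an integer. The group acts by $g(e,\varphi)=(ge,\varphi\circ g^{-1})$.

For $v\in X$ put $x_v=\{(e,\varphi):\varphi(v)>0\}$. Then $gx_v=x_{gv}$, and $|x_u\triangle x_v|$ is the $\ell^1$-norm of $i(u-v)$. So all the $x_v$ lie in one $G$-invariant almost equality class $Q$. If $\rho:\mathbb ZW\to\mathbb ZE$ is induced by $(e,\varphi)\mapsto e$, then
$$\rho(1_{x_u}-1_{x_v})=i(u-v).\tag{8.1}$$

Every member of $\mathcal F$ fixes a point of $X$, so it is elliptic. The stabiliser of $(e,\varphi)$ lies in $G_e\in\mathcal F$. Hence Theorem C applies.

It remains to show that every elliptic subgroup $L$ belongs to $\mathcal F$. Suppose $L$ fixes $y\in Q$. By (8.1), the element
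$$\xi=v-s\rho(1_{x_v}-1_y)\in\mathbb ZX$$
does not depend on $v\in X$. It is therefore $L$-invariant. It has augmentation $1$, so its support is a finite nonempty $L$-invariant subset of $X$. The kernel $J$ of the action of $L$ on this subset has finite index in $L$ and belongs to $\mathcal F$.

Consider the family
$$\mathcal F'=\{K/J:J\le K\le L,\ K\in\mathcal F\}$$
in the finite group $L/J$. Restrict Bredon modules along the functor
$$(L/J)/(K/J)=L/K\ \longmapsto\ G\times_LL/K=G/K.$$
This restriction is exact and preserves the constant module. It takes a free module $\underline{\mathbb Z}[X']$ to $\underline{\mathbb Z}[(X')^J]$, which is free because $L/J$ acts on $(X')^J$ with stabilisers in $\mathcal F'$. Hence $\operatorname{cd}_{\mathcal F'}(L/J)\le1$. By (III), $L/J\in\mathcal F'$, that is, $L\in\mathcal F$.

So in the tree $T$ of Theorem C, the fixed set $T^K$ is a nonempty subtree for $K\in\mathcal F$ and is empty otherwise. Thus $T$ is a model for $E_{\mathcal F}G$. The last sentence of Theorem B follows, since each of the two dimensions is zero exactly when $G\in\mathcal F$ [GMP, §2]. ∎

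## References

[De] D. Degrijse, *A cohomological characterization of locally virtually cyclic groups*, Adv. Math. 305 (2017).

[DD] W. Dicks and M. J. Dunwoody, *Groups acting on graphs*, Cambridge Studies in Advanced Mathematics 17, 1989.

[D1] M. J. Dunwoody, *Accessibility and groups of cohomological dimension one*, Proc. London Math. Soc. 38 (1979).

[D2] M. J. Dunwoody, *Cutting up graphs*, Combinatorica 2 (1982).

[D3] M. J. Dunwoody, *Structure trees and networks*, arXiv:1311.3929.

[D4] M. J. Dunwoody, *Structure trees, networks and almost invariant sets*, in Groups, Graphs and Random Walks, LMS Lecture Note Series 436 (2017), 137–175.

[D5] M. J. Dunwoody, *The Kropholler Conjecture*, arXiv:2205.04375.

[DR] M. J. Dunwoody and M. A. Roller, *Splitting groups over polycyclic-by-finite subgroups*, Bull. London Math. Soc. 25 (1993).

[GMP] M. Grant, E. Meir and I. Patchkoria, *Equivariant dimensions of groups with operators*, arXiv:1912.01692.

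[HT] M. F. Hagen and N. W. M. Touikan, *Panel collapse and its applications*, arXiv:1712.06553.

[KN] A. Kar and G. A. Niblo, *Relative ends, $\ell^2$-invariants and property (T)*, arXiv:1003.2370.

[Ni] B. Nica, *Cubulating spaces with walls*, Algebr. Geom. Topol. 4 (2004).

[Pe] N. Petrosyan, *Decomposing groups by codimension-1 subgroups*, arXiv:1911.04401.

[Ro] M. Roller, *Poc sets, median algebras and group actions*, arXiv:1607.07747.

[Sa1] M. Sageev, *Ends of group pairs and non-positively curved cube complexes*, Proc. London Math. Soc. 71 (1995).

[Sa2] M. Sageev, *Codimension-1 subgroups and splittings of groups*, J. Algebra 189 (1997).

[St] J. R. Stallings, *On torsion-free groups with infinitely many ends*, Ann. of Math. 88 (1968).

[Sw] R. G. Swan, *Groups of cohomological dimension one*, J. Algebra 12 (1969).
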